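\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[margin=0.9in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\title[Eigenvalue curves and P\'olya's inequalities]{Eigenvalue curves and P\'olya's inequalities\\ on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35P15; Secondary 34C10, 81Q10.}
\keywords{P\'olya's conjecture, Berezin--Li--Yau inequality, Kr\"oger inequality, Dirac system, magnetic Laplacian.}

\begin{document}

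\begin{abstract}
We study the Dirichlet and Neumann eigenvalues of an arbitrary open set of finite measure in $\R^d$ through the eigenvalue curves of a Dirac system with a parameter in its boundary condition. We improve, in every dimension, the constants of Berezin--Li--Yau and of Kr\"oger in the bounds towards P\'olya's conjecture. In particular, each Dirichlet eigenvalue is at least $0.9$ times the conjectured lower bound, and each Neumann eigenvalue is at most $1.22$ times the conjectured upper bound; in the plane the classical factors are $1/2$ and $2$. For the three-dimensional Dirichlet Laplacian with a constant magnetic field, we determine the best constant in P\'olya's inequality over all domains: it is $2/\sqrt3$ times the semiclassical one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weyl's law states that the number of eigenvalues of the Laplacian below a high energy is asymptotic to a volume in phase space. In 1954, P\'olya \cite{Polya54} conjectured that this volume is in fact a bound at every energy: an upper bound under Dirichlet conditions, and a lower bound under Neumann conditions. This article deals with the constants that can be achieved in these two inequalities when nothing is assumed on the domain.

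\medskip

In what follows, $d\geq2$ and $\Omega\subset\R^d$ is a nonempty open set of finite measure. We write $\lambda_1\leq\lambda_2\leq\ldots$ for its Dirichlet eigenvalues, and $0=\mu_1\leq\mu_2\leq\ldots$ for the min-max values of its Neumann Laplacian. For $\lambda>0$ we set
$$
N_D(\lambda):=\#\{j:\lambda_j<\lambda\},\qquad
N_N(\lambda):=\#\{j:\mu_j<\lambda\},\qquad
W(\lambda):=\frac{\omega_d}{(2\pi)^d}|\Omega|\lambda^{d/2},
$$
where $\omega_d$ is the volume of the unit ball of $\R^d$. Thus $N_D(\lambda)$ and $N_N(\lambda)$ are the suprema of the dimensions of the subspaces of $C_c^\infty(\Omega)$ and of $H^1(\Omega)$, respectively, on which $\int_\Omega(|\nabla u|^2-\lambda|u|^2)$ is negative definite. P\'olya's conjecture reads
\begin{equation}\label{Eq:Polya}
N_D(\lambda)\leq W(\lambda)\leq N_N(\lambda)\quad\text{for all }\lambda>0.
\end{equation}

\medskip

The conjecture holds for domains that tile the space \cite{Kellner,Polya61}. Its Dirichlet part is also known for certain products \cite{Laptev} and for balls, and its Neumann part for the disk \cite{FLPS}. Very recently, both parts have been obtained for simply connected planar Lipschitz domains; see the preprints \cite{TangWang,NeumannPolya}, as well as the exact formula of Baur \cite{Baur}. We refer to \cite{HJLW,JiangLin} for further examples and for estimates which are valid above an energy depending on $\Omega$.

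For general domains, the inequalities of Berezin \cite{Berezin}, Li and Yau \cite{LiYau}, and Kr\"oger \cite{Kroger} give
\begin{equation}\label{Eq:Classical}
N_D(\lambda)\leq\Big(1+\frac2d\Big)^{d/2}W(\lambda)
\quad\text{and}\quad
N_N(\lambda)\geq\frac{2}{d+2}\,W(\lambda);
\end{equation}
see also \cite{Laptev}. These bounds have been refined by terms whose relative size vanishes at high energy \cite{FLP,Melas}, and better constants are available for convex sets \cite{Filonov,FrankLarson}. To the best of our knowledge, the problem of improving the constants in \eqref{Eq:Classical} for arbitrary domains has remained open. The obstacle is that \eqref{Eq:Classical} comes from estimates for sums of eigenvalues which are already asymptotically sharp. All the loss occurs in passing from the sums to the counting functions.

\medskip

We avoid sums by using eigenvalue curves, which resemble those of Arrizabalaga, Mas, Sanz-Perela, and Vega \cite{AMSV}. They place the MIT bag operator in a family of Dirac operators in which a parameter $\tau$ prescribes the ratio between the two components of the spinor on the boundary. The eigenvalues then form increasing curves, whose speed is a boundary norm of the eigenfunction divided by its interior norm. The lowest curves start at the edge of the spectral gap, and the other finite endpoints of the curves are given by Dirichlet eigenvalues. Hence, the Dirichlet spectrum can be studied by following these curves.

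We work with a Dirac system in a single variable, whose matrix coefficient records the sections of $\Omega$ by parallel hyperplanes. The system is designed so that the total amount of $\tau$ spent by all the curves below a given level can be computed exactly, and this amount is bounded in terms of $|\Omega|$ alone. Since a curve spends $\pi$ to reach each Dirichlet eigenvalue, a bound for $N_D$ follows.

Our ingredients have a history of their own. In one variable, eigenvalue curves are the inverse functions of matrix Pr\"ufer angles, and the identities of Section~\ref{Sec:Param} belong to the classical theory of canonical systems \cite{Atkinson,GohbergKrein}. Counting eigenphases by means of the determinant of a unitary operator is also the principle behind \cite{Baur,TangWang,NeumannPolya}, where the operator is a transport along the boundary curve. Treating $d-1$ variables as an operator-valued coefficient goes back to \cite{Laptev,LaptevWeidl}. The new step is the comparison of Section~\ref{Sec:Reduction}, which does not involve $\partial\Omega$ and therefore works for any dimension and topology.

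\medskip

The following notation is used in the sequel.

\medskip
\begin{center}
\begin{tabular}{lcl}
\hline\hline
\rule{0pt}{3ex}$(t,y)$ && a point of $\R^d$, with $t\in\R$ and $y\in\R^{d-1}$\\
$\Omega_t$ && the section $\{y\in\R^{d-1}:(t,y)\in\Omega\}$\\
$\chi_E$ && multiplication by the characteristic function of $E$\\
$x_+$ && positive part of a number or of a self-adjoint operator\\
$\langle\cdot,\cdot\rangle$ && scalar product of $\C^n$ or $L^2(\R^{d-1})$, linear in the first entry\\
$I$ && identity matrix\\[1ex]
\hline\hline
\end{tabular}
\end{center}
\medskip

\subsection{Eigenvalue curves for a cylinder}\label{Subsec:Cylinder}

Let us first look at $\Omega=(0,\ell)\times E$, where everything is explicit. Each Dirichlet eigenvalue $\lambda_j(E)<\lambda$ of the section gives a wave number $h_j:=(\lambda-\lambda_j(E))^{1/2}$, to which we attach the problem
$$
a'=\kappa h_jb,\qquad b'=-\kappa h_ja,\qquad a(0)=0,\qquad \cos\tau\,a(\ell)=\sin\tau\,b(\ell).
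$$
Here $\kappa$ is the eigenvalue, and $\tau\in\pi\Z$ corresponds to the Dirichlet condition for $a$. The eigenvalue curve which starts at the origin is $\kappa_j(\tau)=\tau/(\ell h_j)$, and it reaches the level $1$ at $\tau=\ell h_j$. By separation of variables, $N_D(\lambda)$ is the total number of positive multiples of $\pi$ that the curves pass before reaching this level. Therefore, for every $s>0$,
\begin{equation}\label{Eq:Cylinder}
N_D(\lambda)\leq\frac\ell\pi\sum_j h_j\leq\frac{\ell}{2\pi s}\sum_j\big(\lambda+s^2-\lambda_j(E)\big)_+ ,
\end{equation}
and the last sum is controlled by Berezin's inequality on $E$.

For a general set the transversal eigenfunctions depend on $t$, and this argument breaks down. We will replace the numbers $h_j$ by the compression to $\Omega_t$ of one operator on $\R^{d-1}$, namely $(\lambda+s^2+\Delta_y)_+/(2s)$. This operator does not depend on $t$, and as a result the variation of the sections produces no error term.

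\subsection{Main results}

Let us define
\begin{equation}\label{Eq:Constants}
C_d:=\frac{2\omega_{d-1}}{\omega_d}\,\frac{(d+1)^{(d-1)/2}}{d^{d/2}}
\qquad\text{and}\qquad
c_d:=\frac{4\omega_{d-1}}{(d+1)\,\omega_d}.
\end{equation}
Our first result, proved in Section~\ref{Sec:Reduction}, improves both inequalities in \eqref{Eq:Classical}.

\begin{theorem}\label{Th:Main}
Let $d\geq2$ and let $\Omega\subset\R^d$ be an open set of finite measure. For every $\lambda>0$,
\begin{itemize}
\item[$(i)$] $N_D(\lambda)\leq C_d\,W(\lambda)$,
\item[$(ii)$] $N_N(\lambda)\geq c_d\,W(\lambda)$.
\end{itemize}
\end{theorem}

One has $C_2=2\sqrt3/\pi$, $C_3=2/\sqrt3$, and $C_d<\sqrt{2e/\pi}<1.32$ for all $d$. The table compares the rounded values with the classical ones; the conjectured value is $1$ in every entry.

\medskip
\begin{center}
\begin{tabular}{lccccc}
\hline\hline
\rule{0pt}{3ex}$d$ & $2$ & $3$ & $4$ & $5$ & $d\uparrow+\infty$\\
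\hline
\rule{0pt}{3ex}Berezin--Li--Yau & $2$ & $2.152$ & $2.250$ & $2.319$ & $e$\\
$C_d$ & $1.103$ & $1.155$ & $1.186$ & $1.207$ & $\sqrt{2e/\pi}$\\[1ex]
Kr\"oger & $0.5$ & $0.4$ & $0.333$ & $0.286$ & $\sim2/d$\\
$c_d$ & $0.849$ & $0.75$ & $0.679$ & $0.625$ & $\sim\sqrt{8/(\pi d)}$\\[1ex]
\hline\hline
\end{tabular}
\end{center}
\medskip

In terms of $w_j:=4\pi^2\big(j/(\omega_d|\Omega|)\big)^{2/d}$, the conjecture \eqref{Eq:Polya} says that $\mu_{j+1}\leq w_j\leq\lambda_j$. Theorem~\ref{Th:Main} takes the following form; see Appendix~\ref{Sec:Constants}.

\begin{corollary}\label{Cor:Eigenvalues}
For every $d\geq2$, every open set $\Omega\subset\R^d$ of finite measure, and every $j\geq1$,
$$
\lambda_j\geq C_d^{-2/d}\,w_j>0.9\,w_j
\qquad\text{and}\qquad
\mu_{j+1}\leq c_d^{-2/d}\,w_j<1.22\,w_j .
$$
\end{corollary}

We next turn to a problem for which the method gives the exact answer. Let $d=3$ and $\beta>0$, and let $N_\beta(\lambda)$ be the number of eigenvalues smaller than $\lambda$ of the Dirichlet realization in $\Omega$ of
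\begin{equation}\label{Eq:Landau}
-\partial_t^2+L_\beta,\qquad
L_\beta:=\big(-i\partial_{y_1}+\tfrac\beta2y_2\big)^2+\big(-i\partial_{y_2}-\tfrac\beta2y_1\big)^2 .
\end{equation}
Up to a rotation and a change of gauge, this is the Laplacian with an arbitrary constant magnetic field of strength $\beta$. Frank, Loss, and Weidl \cite{FLW} discovered that P\'olya's inequality fails in the presence of such a field, and they found the optimal substitutes for it in the plane. For general domains in $\R^3$, the inequality of Erd\H{o}s, Loss, and Vougalter \cite{ELV} yields $N_\beta\leq(5/3)^{3/2}W$. The next theorem identifies the best constant.

\begin{theorem}\label{Th:Magnetic}
Let $\beta>0$ and let $\Omega\subset\R^3$ be an open set of finite measure. Then,
\begin{itemize}
\item[$(i)$] $N_\beta(\lambda)\leq\frac{2}{\sqrt3}\,W(\lambda)$ for all $\lambda>0$,
\item[$(ii)$] $N_\beta(\lambda)\leq\frac{\beta}{2\pi^2}\sqrt{\lambda-\beta}\,|\Omega|$ for all $\lambda\in(\beta,2\beta]$.
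\end{itemize}
For each $\beta>0$, the constant in $(i)$ cannot be lowered. The same is true of the constant in $(ii)$, for each $\beta>0$ and each $\lambda\in(\beta,2\beta]$.
\end{theorem}

The number $2/\sqrt3$ appears in \cite{FLW} as the optimal excess factor for planar Riesz means of order $1/2$, which governs cylinders parallel to the field. The example showing optimality is essentially the one in that work, and it is recalled in Appendix~\ref{Sec:Sharp}. Our contribution is that no other domain does worse.

\begin{remark}
Theorem~\ref{Th:Main} does not prove P\'olya's conjecture. The upper bound uses no information on the transversal operator other than its Riesz mean of order one; see Proposition~\ref{Prop:General}. By Theorem~\ref{Th:Magnetic}, an argument with this feature cannot go below $C_3$ in dimension three.
\end{remark}

\subsection*{Organization of the paper}

Section~\ref{Sec:Param} introduces the Dirac system and describes its eigenvalue curves. In Section~\ref{Sec:Counting} the curves are used to count eigenvalues in one variable. Section~\ref{Sec:Reduction} compares the operators on $\Omega$ with this system and establishes the inequalities in Theorems~\ref{Th:Main} and~\ref{Th:Magnetic}. Appendix~\ref{Sec:Constants} contains the estimates for $C_d$ and $c_d$, and Appendix~\ref{Sec:Sharp} the optimality statement of Theorem~\ref{Th:Magnetic}.

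\section{Parametrization and monotonicity}\label{Sec:Param}

Let $J=(t_-,t_+)$ be an interval, bounded or not, and let $A$ and $B$ be integrable functions on $J$ with values in the Hermitian $n\times n$ matrices. We fix $\tau_0\in\{0,\pi/2\}$ and, for $\tau,\kappa\in\R$, we consider the problem
\begin{equation}\label{Eq:System}
\left\{
\begin{array}{ll}
a'=\kappa Ab,\quad b'=-\kappa Ba & \text{in }J,\\
\cos\tau_0\,a=\sin\tau_0\,b & \text{at }t_-,\\
\cos\tau\,a=\sin\tau\,b & \text{at }t_+,
\end{array}
\right.
\end{equation}
for absolutely continuous functions $a,b:J\to\C^n$. We say that $\kappa$ is an eigenvalue if there is a nonzero solution, and its multiplicity is the dimension of the space of solutions. The coefficients being integrable, the fundamental matrix of the system has invertible limits at $t_\pm$, and it is an entire function of $\kappa$ for each $t\in[t_-,t_+]$.

\subsection{The boundary matrix}

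We first rewrite \eqref{Eq:System} as an equation at $t_+$. Let $X(t,\kappa)$ and $Y(t,\kappa)$ be the $n\times n$ matrices which solve
$$
X'=\kappa AY,\qquad Y'=-\kappa BX,\qquad X(t_-,\kappa)=\sin\tau_0\,I,\qquad Y(t_-,\kappa)=\cos\tau_0\,I,
$$
and set $F_\pm:=Y\pm iX$ and $G:=X^*X+Y^*Y$.

\begin{lemma}\label{Lemma:Boundary}
For every $\kappa\in\R$, the matrices $F_\pm$ and $G$ are invertible on $[t_-,t_+]$. Moreover,
\begin{itemize}
\item[$(i)$] the matrix $S(\kappa):=F_+(t_+,\kappa)F_-(t_+,\kappa)^{-1}$ is unitary,
\item[$(ii)$] the space of solutions of \eqref{Eq:System} has the same dimension as $\ker(S(\kappa)-e^{2i\tau})$,
\item[$(iii)$] the matrix $P:=YG^{-1}Y^*$ satisfies $0\leq P\leq I$, and
$$
\det S(\kappa)=\exp\Big(2in\tau_0+2i\kappa\int_J\Tr\big(B+(A-B)P\big)\,dt\Big).
$$
\end{itemize}
\end{lemma}

\begin{proof}
The solutions of the first two lines of \eqref{Eq:System} are $(a,b)=(Xc,Yc)$ with $c\in\C^n$. If $c\neq0$ they vanish nowhere on $[t_-,t_+]$, and thus $G>0$. The matrix $X^*Y-Y^*X$ has zero derivative and vanishes at $t_-$. Hence,
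\begin{equation}\label{Eq:FF}
F_+^*F_+=F_-^*F_-=G .
\end{equation}
This gives the invertibility of $F_\pm$ and $(i)$. The last line of \eqref{Eq:System} is equivalent to $b+ia=e^{2i\tau}(b-ia)$ at $t_+$, that is, to $S(\kappa)F_-c=e^{2i\tau}F_-c$. This proves $(ii)$.

By \eqref{Eq:FF} we have $F_\pm^{-1}=G^{-1}F_\pm^*$. Adding the two identities $F_\pm G^{-1}F_\pm^*=I$, we find that $XG^{-1}X^*=I-P$, whence $0\leq P\leq I$. The logarithmic derivative of $\det(F_+F_-^{-1})$ with respect to $t$ equals
\begin{align*}
\Tr\big(G^{-1}(F_+^*F_+'-F_-^*F_-')\big)
&=2i\Tr\big(G^{-1}(Y^*X'-X^*Y')\big)\\
&=2i\kappa\Tr\big(G^{-1}(Y^*AY+X^*BX)\big)
=2i\kappa\Tr\big(AP+B(I-P)\big).
\end{align*}
Since $F_+F_-^{-1}=e^{2i\tau_0}I$ at $t_-$, we get $(iii)$.
\end{proof}

\subsection{The eigenvalue curves}

It is convenient to describe the curves by giving $\tau$ as a function of $\kappa$.

\begin{proposition}\label{Prop:Curves}
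There exist real analytic functions $\tau_1,\ldots,\tau_n:\R\to\R$, with $\tau_j(0)=\tau_0$, such that the space of solutions of \eqref{Eq:System} has dimension
\begin{equation}\label{Eq:Multiplicity}
\#\{j\in\{1,\ldots,n\}:\ \tau_j(\kappa)-\tau\in\pi\Z\}.
\end{equation}
They satisfy
\begin{equation}\label{Eq:SumRule}
\sum_{j=1}^n\big(\tau_j(\kappa)-\tau_0\big)=\kappa\int_J\Tr\big(B+(A-B)P\big)\,dt\quad\text{for all }\kappa\in\R.
\end{equation}
\end{proposition}

\begin{proof}
The matrix $S(\kappa)$ is holomorphic near $\R$ and unitary on $\R$. For such a family, the eigenvalues repeated according to multiplicity, together with a corresponding basis of eigenvectors, can be chosen real analytic on $\R$; see \cite[Theorem II.1.10 and II-\S4.2]{Kato}. As $S(0)=e^{2i\tau_0}I$, we may write the eigenvalues as $e^{2i\tau_j(\kappa)}$ with $\tau_j$ real analytic and $\tau_j(0)=\tau_0$. Then \eqref{Eq:Multiplicity} is Lemma~\ref{Lemma:Boundary}~$(ii)$. By Lemma~\ref{Lemma:Boundary}~$(iii)$, the two sides of \eqref{Eq:SumRule} differ by a multiple of $\pi$. They are continuous in $\kappa$ and vanish at $\kappa=0$, so they are equal.
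\end{proof}

When $A=B$, the right-hand side of \eqref{Eq:SumRule} does not involve the solutions of the system, even though the matrices $A(t)$ need not commute with each other. The next lemma concerns this case, and it is the counterpart of the derivative formula in \cite[Section 3]{AMSV}.

\begin{lemma}\label{Lemma:Monotone}
Assume that $A=B=h$, with $h(t)$ positive definite for almost every $t$. Then each $\tau_j$ is strictly increasing. More precisely, for every $\kappa\in\R$ there is a nonzero solution $(a,b)$ of \eqref{Eq:System} with $\tau=\tau_j(\kappa)$ such that
\begin{equation}\label{Eq:Derivative}
\frac{d\tau_j}{d\kappa}(\kappa)=\frac{\int_J\big(\langle ha,a\rangle+\langle hb,b\rangle\big)\,dt}{|a(t_+)|^2+|b(t_+)|^2}>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $v(\kappa)$ be an analytic eigenvector of $S(\kappa)$ for $e^{2i\tau_j(\kappa)}$. Set $c:=F_-(t_+,\kappa)^{-1}v(\kappa)$ and $(a,b):=(Xc,Yc)$. Denoting by a dot the derivative with respect to $\kappa$, we have $\dot a'=hb+\kappa h\dot b$ and $\dot b'=-ha-\kappa h\dot a$. Since $h$ is Hermitian,
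\begin{equation}\label{Eq:Wronskian}
\big(\langle\dot a,b\rangle-\langle\dot b,a\rangle\big)'=\langle ha,a\rangle+\langle hb,b\rangle .
\end{equation}
At $t_+$, the boundary condition gives $a=\sin\tau_j\,w$ and $b=\cos\tau_j\,w$, with $w:=\sin\tau_j\,a+\cos\tau_j\,b$. Hence, at this point,
$$
\langle\dot a,b\rangle-\langle\dot b,a\rangle=\dot\tau_j|w|^2=\dot\tau_j\big(|a|^2+|b|^2\big).
$$
The same computation gives $0$ at $t_-$, because $\tau_0$ is fixed. Integrating \eqref{Eq:Wronskian} over $J$ we obtain \eqref{Eq:Derivative}.
\end{proof}

\section{Counting along the curves}\label{Sec:Counting}

In this section we derive from \eqref{Eq:SumRule} two bounds for quadratic forms in one variable. Neither of them has an additive error depending on $n$, which will allow us to take $n$ arbitrarily large in Section~\ref{Sec:Reduction}.

\subsection{Dirichlet conditions}

Here we use the curves with $\tau_0=0$.

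\begin{proposition}\label{Prop:Dirichlet}
Let $J$ be bounded, and let $h$ be a bounded measurable function on $J$, with values in the Hermitian $n\times n$ matrices, such that $h\geq\epsilon I$ for some $\epsilon>0$. Let $\mathcal V$ be a subspace of $H^1_0(J;\C^n)$ such that
$$
\int_J\langle h^{-1}a',a'\rangle\,dt<\int_J\langle ha,a\rangle\,dt\quad\text{for all }a\in\mathcal V\setminus\{0\}.
$$
Then $\dim\mathcal V\leq\frac1\pi\int_J\Tr h\,dt$.
\end{proposition}

\begin{proof}
Endow $L^2(J;\C^n)$ with the squared norm $\int_J\langle ha,a\rangle\,dt$. The form $\int_J\langle h^{-1}a',a'\rangle\,dt$ on $H^1_0(J;\C^n)$ defines a positive self-adjoint operator with compact resolvent and trivial kernel. By the min-max principle, $\dim\mathcal V$ is at most the number of its eigenvalues $\kappa^2$ with $0<\kappa<1$, counted with multiplicity.

An eigenfunction $a$ solves $-(h^{-1}a')'=\kappa^2ha$ and vanishes at $t_\pm$. Thus, with $b:=\kappa^{-1}h^{-1}a'$, the pair $(a,b)$ solves \eqref{Eq:System} for $A=B=h$ and $\tau_0=\tau=0$. By \eqref{Eq:Multiplicity},
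$$
\dim\mathcal V\leq\sum_{j=1}^n\#\{\kappa\in(0,1):\ \tau_j(\kappa)\in\pi\Z\}.
$$
Each $\tau_j$ vanishes at $0$ and is strictly increasing by Lemma~\ref{Lemma:Monotone}. Consequently, the $j$-th term is the number of integers $l$ with $0<l\pi<\tau_j(1)$, and this number is at most $\tau_j(1)/\pi$. Finally, \eqref{Eq:SumRule} gives $\sum_j\tau_j(1)=\int_J\Tr h\,dt$.
\end{proof}

\subsection{Neumann conditions}

We now take $\tau_0=\pi/2$ and $J=\R$. The matrix $B$ will be indefinite, so the curves may fail to be monotone. For a lower bound, however, their continuity and their initial slopes are enough.

\begin{proposition}\label{Prop:Neumann}
Let $A$ and $B$ be integrable functions on $\R$ with values in the Hermitian $n\times n$ matrices, and assume that $A>0$ and $A\geq B$ almost everywhere. Let $\mathcal X$ be the space of absolutely continuous functions $a:\R\to\C^n$ for which $A^{-1}a'$ is essentially bounded. Then there is a finite-dimensional subspace $\mathcal V\subset\mathcal X$ with $\dim\mathcal V\geq\frac1\pi\int_\R\Tr B\,dt$ such that
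$$
\int_\R\langle A^{-1}a',a'\rangle\,dt<\int_\R\langle Ba,a\rangle\,dt\quad\text{for all }a\in\mathcal V\setminus\{0\}.
$$
\end{proposition}

\begin{proof}
The elements of $\mathcal X$ have integrable derivative. Hence they are bounded, and the Hermitian forms
$$
p(a,\tilde a):=\int_\R\langle A^{-1}a',\tilde a'\rangle\,dt
\quad\text{and}\quad
q(a,\tilde a):=\int_\R\langle Ba,\tilde a\rangle\,dt
$$
are well defined on $\mathcal X$. We may assume that $M:=\int_\R B\,dt$ is invertible. Indeed, this holds after replacing $B$ by $B-\epsilon e^{-|t|}I$ for all small $\epsilon>0$. The replacement decreases $q$, and it lowers the bound on the integer $\dim\mathcal V$ by $2n\epsilon/\pi$, which has no effect if $\epsilon$ is small enough.

Let $\mathcal V_0$ be the space of constant functions with values in the positive spectral subspace of $M$. Clearly, $p-q$ is negative definite on $\mathcal V_0$. For $0<\kappa<1$, let $\mathcal V_\kappa\subset\mathcal X$ consist of the first components $a$ of the solutions of \eqref{Eq:System} with $\tau_0=\tau=\pi/2$, that is, with $b(\pm\infty)=0$. If such an $a$ is constant, then $b=0$ and $Ba=0$, so that $Ma=0$ and $a=0$. Therefore, $\dim\mathcal V_\kappa$ is given by \eqref{Eq:Multiplicity}, and $p$ is positive definite on $\mathcal V_\kappa$. Integrating by parts,
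\begin{equation}\label{Eq:Weak}
p(a,\tilde a)=\kappa\int_\R\langle b,\tilde a'\rangle\,dt=\kappa^2q(a,\tilde a)
\quad\text{for all }a\in\mathcal V_\kappa\text{ and }\tilde a\in\mathcal X .
\end{equation}
Thus $p-q=(1-\kappa^{-2})p$ is negative definite on $\mathcal V_\kappa$. The identity $p(a,\cdot)=\kappa^2q(a,\cdot)$ also holds for $\kappa=0$ and $a\in\mathcal V_0$. It follows that the spaces $\mathcal V_\kappa$, for $0\leq\kappa<1$, are mutually orthogonal with respect to both $p$ and $q$. Their sum $\mathcal V$ is therefore direct, and $p-q$ is negative definite on it.

It remains to estimate $\dim\mathcal V$. Set $\theta_j:=\tau_j-\pi/2$. As $\kappa\to0$ we have $X(+\infty,\kappa)=I+O(\kappa^2)$ and $Y(+\infty,\kappa)=-\kappa M+O(\kappa^2)$, and hence
$$
-S(\kappa)=I+2i\kappa M+O(\kappa^2).
$$
The eigenvalues of $-S(\kappa)$ are $e^{2i\theta_j(\kappa)}$, so the slopes $\theta_j'(0)$ are the eigenvalues of $M$. None of them vanishes, and $\dim\mathcal V_0$ is the number of positive ones. In consequence,
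\begin{equation}\label{Eq:DimV}
\dim\mathcal V=\#\{j:\theta_j'(0)>0\}+\sum_{j=1}^n\#\{\kappa\in(0,1):\ \theta_j(\kappa)\in\pi\Z\},
\end{equation}
which is finite because the $\theta_j$ are analytic and nonconstant.

Fix $j$ with $\theta_j(1)>0$. There are at least $\theta_j(1)/\pi$ integers $l$ with $0\leq l\pi<\theta_j(1)$, and each of them contributes a different unit to \eqref{Eq:DimV}. Indeed, if $l\geq1$ then $\theta_j$ takes the value $l\pi$ in $(0,1)$, by continuity. If $l=0$, then either $\theta_j'(0)>0$, or $\theta_j'(0)<0$ and $\theta_j$ has a zero in $(0,1)$. Using \eqref{Eq:SumRule} and that $\Tr((A-B)P)\geq0$, we conclude that
$$
\dim\mathcal V\geq\frac1\pi\sum_{j=1}^n\theta_j(1)_+\geq\frac1\pi\sum_{j=1}^n\theta_j(1)\geq\frac1\pi\int_\R\Tr B\,dt .
$$
\end{proof}

\section{Reduction to one variable}\label{Sec:Reduction}

We now construct the matrices $h$, $A$, and $B$ from the sections of $\Omega$, and we prove the inequalities stated in the introduction.

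\subsection{The upper bounds}

Both upper bounds are particular cases of the following result.

\begin{proposition}\label{Prop:General}
Let $L$ be a nonnegative self-adjoint operator in $L^2(\R^{d-1})$ whose domain contains $C_c^\infty(\R^{d-1})$. Assume that there is a function $\varrho:(0,+\infty)\to[0,+\infty)$ such that
\begin{equation}\label{Eq:Density}
\Tr\big(\chi_E(\mu-L)_+\chi_E\big)\leq\varrho(\mu)|E|
\end{equation}
for all $\mu>0$ and all open sets $E\subset\R^{d-1}$ of finite measure. Let $\lambda>0$, and let $\mathcal E$ be a finite-dimensional subspace of $C_c^\infty(\Omega)$ such that
\begin{equation}\label{Eq:Negative}
\int_\R\big(\|\partial_tu\|^2+\langle Lu,u\rangle-\lambda\|u\|^2\big)\,dt<0
\quad\text{for all }u\in\mathcal E\setminus\{0\},
\end{equation}
where the norms and the scalar product are those of $L^2(\R^{d-1})$. Then,
\begin{equation}\label{Eq:General}
\dim\mathcal E\leq\frac{\varrho(\lambda+s^2)}{2\pi s}\,|\Omega|\quad\text{for all }s>0 .
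\end{equation}
\end{proposition}

\begin{proof}
Choose a bounded interval $J$ such that all the elements of $\mathcal E$ have compact support in $J\times\R^{d-1}$. Consider the bounded nonnegative operator
$$
Z:=\frac1{2s}(\lambda+s^2-L)_+ .
$$
Let $\{e_i\}_{i\geq1}$ be an orthonormal basis of $L^2(\R^{d-1})$, and set $\phi_i:=Z^{1/2}e_i$. Since $\lambda+s^2-L\leq2sZ$, from \eqref{Eq:Negative} and Parseval's identity we get
$$
\int_J\big(\|\partial_tu\|^2+s^2\|u\|^2\big)\,dt
<2s\int_J\langle Zu,u\rangle\,dt
=2s\sum_{i\geq1}\int_J|\langle u,\phi_i\rangle|^2\,dt
$$
for all $u\in\mathcal E\setminus\{0\}$. The partial sums of this series are quadratic forms on a finite-dimensional space, so they converge uniformly on its unit sphere. Hence, there exists $n$ such that
\begin{equation}\label{Eq:Truncated}
\int_J\big(\|\partial_tu\|^2+s^2\|u\|^2\big)\,dt<2s\int_J|a_u|^2\,dt
\quad\text{for all }u\in\mathcal E\setminus\{0\},
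\end{equation}
where $a_u(t):=\big(\langle u(t,\cdot),\phi_i\rangle\big)_{i=1}^n$. In particular, $u\mapsto a_u$ is an injective linear map from $\mathcal E$ into $C_c^\infty(J;\C^n)$.

For $t\in J$ and $\epsilon>0$, we define $T_t:L^2(\R^{d-1})\to\C^n$ and the matrix $h(t)$ by
$$
T_tf:=\big(\langle\chi_{\Omega_t}f,\phi_i\rangle\big)_{i=1}^n
\qquad\text{and}\qquad
h(t):=T_tT_t^*+\epsilon I .
$$
The entries of $T_tT_t^*$ are $\int_{\Omega_t}\phi_j\overline{\phi_i}\,dy$, which are bounded and measurable in $t$. Moreover, by \eqref{Eq:Density}, for almost every $t$ it holds that
\begin{equation}\label{Eq:Trace}
\Tr(T_tT_t^*)=\sum_{i=1}^n\|\chi_{\Omega_t}Z^{1/2}e_i\|^2
\leq\Tr(\chi_{\Omega_t}Z\chi_{\Omega_t})
\leq\frac{\varrho(\lambda+s^2)}{2s}\,|\Omega_t| .
\end{equation}

The essential observation is that $u(t,\cdot)$ and $\partial_tu(t,\cdot)$ both vanish outside $\Omega_t$, while the $\phi_i$ do not depend on $t$. Therefore,
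$$
a_u(t)=T_t\,u(t,\cdot)\qquad\text{and}\qquad a_u'(t)=T_t\,\partial_tu(t,\cdot),
$$
and no derivative of $T_t$ appears. From $T_tT_t^*\leq h(t)$ we see that $h(t)^{-1/2}T_t$ is a contraction. Thus,
\begin{equation}\label{Eq:Contraction}
\langle h^{-1}a_u,a_u\rangle\leq\|u\|^2
\qquad\text{and}\qquad
\langle h^{-1}a_u',a_u'\rangle\leq\|\partial_tu\|^2
\quad\text{for all }t\in J .
\end{equation}
We combine \eqref{Eq:Truncated} and \eqref{Eq:Contraction} with the matrix inequality $2sI-s^2h^{-1}\leq h$ to obtain
$$
\int_J\langle h^{-1}a_u',a_u'\rangle\,dt
<\int_J\big\langle(2sI-s^2h^{-1})a_u,a_u\big\rangle\,dt
\leq\int_J\langle ha_u,a_u\rangle\,dt
$$
for all $u\in\mathcal E\setminus\{0\}$. Now Proposition~\ref{Prop:Dirichlet} and \eqref{Eq:Trace} yield
$$
\dim\mathcal E\leq\frac1\pi\int_J\Tr h\,dt\leq\frac{\varrho(\lambda+s^2)}{2\pi s}\,|\Omega|+\frac{n\epsilon|J|}{\pi}.
$$
Since $n$ and $J$ do not depend on $\epsilon$, we finish the proof by letting $\epsilon\downarrow0$.
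\end{proof}

It only remains to compute $\varrho$ and to choose $s$.

\begin{proof}[Proof of Theorem~\ref{Th:Main}~$(i)$]
For $L=-\Delta_y$, the Fourier transform shows that \eqref{Eq:Density} holds, with equality, for
\begin{equation}\label{Eq:Rho}
\varrho_0(\mu):=\frac1{(2\pi)^{d-1}}\int_{\R^{d-1}}(\mu-|\xi|^2)_+\,d\xi
=\frac{2\omega_{d-1}}{(d+1)(2\pi)^{d-1}}\,\mu^{(d+1)/2}.
\end{equation}
We apply Proposition~\ref{Prop:General} with $\dim\mathcal E=N_D(\lambda)$ and $s^2=\lambda/d$. This gives
$$
N_D(\lambda)\leq\frac{2\omega_{d-1}\sqrt d}{(d+1)(2\pi)^d}\Big(\frac{d+1}{d}\Big)^{(d+1)/2}|\Omega|\lambda^{d/2}=C_d\,W(\lambda).
$$
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem~\ref{Th:Magnetic}]
The spectrum of $L_\beta$ in $L^2(\R^2)$ consists of the Landau levels $(2l+1)\beta$, for $l=0,1,\ldots$ The corresponding projections $\Pi_l$ satisfy $\Tr(\chi_E\Pi_l\chi_E)=\beta|E|/(2\pi)$; see \cite{ELV,FLW}. Hence \eqref{Eq:Density} holds with
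$$
\varrho_\beta(\mu):=\frac\beta{2\pi}\sum_{l\geq0}\big(\mu-(2l+1)\beta\big)_+ .
$$
The function $x\mapsto(\mu-x)_+$ is convex, so its value at $(2l+1)\beta$ does not exceed its mean over $(2l\beta,(2l+2)\beta)$. It follows that $\varrho_\beta(\mu)\leq\mu^2/(8\pi)$, which is $\varrho_0(\mu)$ for $d=3$. As in the previous proof, we get $N_\beta(\lambda)\leq C_3W(\lambda)$, and this is $(i)$.

If $\beta<\lambda\leq2\beta$, we choose $s^2=\lambda-\beta$ instead. Then $\lambda+s^2\leq3\beta$, so that $\varrho_\beta(\lambda+s^2)=\beta s^2/\pi$, and \eqref{Eq:General} becomes $(ii)$.
\end{proof}

\subsection{The lower bound}

For the Neumann problem the comparison goes in the opposite direction: the functions given by Proposition~\ref{Prop:Neumann} are turned into test functions on $\Omega$.

\begin{proof}[Proof of Theorem~\ref{Th:Main}~$(ii)$]
Set $k:=\sqrt\lambda$. Let $\{\phi_i\}_{i\geq1}$ be an orthonormal basis of the space of functions in $L^2(\R^{d-1})$ whose Fourier transform is supported in $\{|\xi|\leq k\}$. These functions are smooth and, by Parseval's identity, for every $y\in\R^{d-1}$ we have
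\begin{equation}\label{Eq:Parseval}
\sum_{i\geq1}|\phi_i(y)|^2=\int_{|\xi|<k}\frac{d\xi}{(2\pi)^{d-1}}
\qquad\text{and}\qquad
\sum_{i\geq1}|\nabla\phi_i(y)|^2=\int_{|\xi|<k}\frac{|\xi|^2\,d\xi}{(2\pi)^{d-1}} .
\end{equation}
Fix $n$, and write $f_c:=\sum_{i=1}^nc_i\phi_i$ for $c\in\C^n$. We define Hermitian matrices $g(t)$ and $B(t)$ by
$$
\langle g(t)c,c\rangle:=\int_{\Omega_t}|f_c|^2\,dy
\qquad\text{and}\qquad
\langle B(t)c,c\rangle:=\frac1k\int_{\Omega_t}\big(k^2|f_c|^2-|\nabla f_c|^2\big)\,dy .
$$
By \eqref{Eq:Parseval}, their entries are bounded by a multiple of $|\Omega_t|$, and thus they are integrable on $\R$. In addition, $0\leq g\leq I$ and $B\leq kg$. Set
$$
\alpha(t):=\min\big\{1,\ \Tr g(t)+e^{-|t|}\big\}\qquad\text{and}\qquad A(t):=k\,\alpha(t)I .
$$
Then $A$ is integrable, $0<A\leq kI$, and $A\geq kg\geq B$.

Let $\mathcal V$ be the space given by Proposition~\ref{Prop:Neumann}. For $a\in\mathcal V\setminus\{0\}$, the function $u(t,y):=f_{a(t)}(y)$ is bounded and Lipschitz on $\R^d$, so it belongs to $H^1(\Omega)$. Using that $g\leq I\leq kA^{-1}$, we get
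$$
\int_\Omega\big(|\nabla u|^2-\lambda|u|^2\big)
=\int_\R\big(\langle ga',a'\rangle-k\langle Ba,a\rangle\big)\,dt
\leq k\int_\R\big(\langle A^{-1}a',a'\rangle-\langle Ba,a\rangle\big)\,dt<0 .
$$
In particular, the linear map $a\mapsto u|_\Omega$ is injective on $\mathcal V$, and
$$
N_N(\lambda)\geq\dim\mathcal V\geq\frac1\pi\int_\R\Tr B\,dt
=\frac1{\pi k}\int_\Omega\sum_{i=1}^n\big(k^2|\phi_i|^2-|\nabla\phi_i|^2\big)\,dy\,dt .
$$
We let $n\uparrow+\infty$. By \eqref{Eq:Parseval}, dominated convergence, and \eqref{Eq:Rho}, the right-hand side tends to $\varrho_0(\lambda)|\Omega|/(\pi k)=c_d\,W(\lambda)$.
\end{proof}

\appendix

\section{Properties of the constants}\label{Sec:Constants}

We have $\omega_{d-1}/\omega_d=\Gamma(\frac d2+1)/\big(\sqrt\pi\,\Gamma(\frac{d+1}2)\big)$. The logarithmic convexity of $\Gamma$ gives
$$
\frac d{2\pi}\leq\Big(\frac{\omega_{d-1}}{\omega_d}\Big)^2\leq\frac{d+1}{2\pi},
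$$
and inserting this in \eqref{Eq:Constants} we obtain
\begin{equation}\label{Eq:ConstantBounds}
C_d^2\leq\frac2\pi\Big(1+\frac1d\Big)^d<\frac{2e}\pi
\qquad\text{and}\qquad
c_d^{-2}\leq\frac{\pi(d+1)^2}{8d}.
\end{equation}
In particular, $C_d<2\leq(1+2/d)^{d/2}$ and $c_d>2/(d+2)$. Thus Theorem~\ref{Th:Main} improves \eqref{Eq:Classical} for every $d\geq2$.

\begin{proof}[Proof of Corollary~\ref{Cor:Eigenvalues}]
Note that $W(\lambda)=j(\lambda/w_j)^{d/2}$. Since $N_D(\lambda)\geq j$ for $\lambda>\lambda_j$, and $N_N(\lambda)\leq j$ for $\lambda\leq\mu_{j+1}$, Theorem~\ref{Th:Main} yields $\lambda_j\geq C_d^{-2/d}w_j$ and $\mu_{j+1}\leq c_d^{-2/d}w_j$.

We must still check that $C_d^2<(10/9)^d$ and $c_d^{-2}<1.22^d$. For $d=2,3,4,5$, this follows from the values
$$
C_d=\frac{2\sqrt3}{\pi},\ \frac2{\sqrt3},\ \frac{5\sqrt5}{3\pi},\ \frac{27}{10\sqrt5}
\qquad\text{and}\qquad
c_d=\frac8{3\pi},\ \frac34,\ \frac{32}{15\pi},\ \frac58 .
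$$
For $d\geq6$ we use \eqref{Eq:ConstantBounds}. On the one hand, $2e/\pi<1.74<(10/9)^6$. On the other hand, $\pi(d+1)^2/(8d)<3.21<1.22^6$ for $d=6$, and when $d\geq6$ increases by one this quantity is multiplied by less than $(d+2)/(d+1)<1.22$.
\end{proof}

\section{The magnetic cylinder}\label{Sec:Sharp}

Here we complete the proof of Theorem~\ref{Th:Magnetic} by filling the lowest Landau level in a large cylinder, as in \cite{FLW}. Fix $\lambda>\beta$ and $\delta\in(0,1)$. For $R>1$, let
$$
\Omega_R:=(0,R)\times\{y\in\R^2:|y|<R\}\qquad\text{and}\qquad\eta(y):=\min\{1,(R-|y|)_+\}.
$$
For $j=0,1,\ldots$, let $f_j$ be the normalization in $L^2(\R^2)$ of $(y_1+iy_2)^je^{-\beta|y|^2/4}$. Then $L_\beta f_j=\beta f_j$, and an integration by parts shows that the quadratic form of $L_\beta$ at $\eta f_j$ equals
$$
\beta\|\eta f_j\|^2+\|f_j\nabla\eta\|^2 .
$$
With respect to the probability measure $|f_j|^2\,dy$, the function $\beta|y|^2/2$ has mean and variance equal to $j+1$. By Chebyshev's inequality, the set $\{|y|>R-1\}$ has probability $O(R^{-2})$, uniformly for $j+1\leq(1-\delta)\beta R^2/2$. For these indices, the Rayleigh quotient of $\eta f_j$ is therefore $\beta+O(R^{-2})$.

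Consider now the functions
$$
\sin(\pi lt/R)\,\eta(y)f_j(y),\qquad 1\leq j+1\leq(1-\delta)\frac{\beta R^2}2,\qquad 1\leq l\leq(1-\delta)\frac{R\sqrt{\lambda-\beta}}{\pi},
$$
with $j$ and $l$ integers. They belong to $H^1_0(\Omega_R)$. Since $\eta$ is radial, they are mutually orthogonal both in $L^2(\Omega_R)$ and with respect to the quadratic form of \eqref{Eq:Landau}. For $R$ large, their Rayleigh quotients are smaller than $\lambda$. Counting them, and then letting $\delta\downarrow0$, we find that the counting function of $\Omega_R$ satisfies
$$
\liminf_{R\uparrow+\infty}\frac{N_\beta(\lambda)}{|\Omega_R|}\geq\frac{\beta}{2\pi^2}\sqrt{\lambda-\beta}.
$$
This shows that Theorem~\ref{Th:Magnetic}~$(ii)$ is optimal. For $\lambda=3\beta/2$ the right-hand side equals $\frac2{\sqrt3}\cdot\frac{\lambda^{3/2}}{6\pi^2}$. Since $W(\lambda)=|\Omega|\lambda^{3/2}/(6\pi^2)$ in dimension three, Theorem~\ref{Th:Magnetic}~$(i)$ is optimal too.

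\begin{thebibliography}{99}

\bibitem{AMSV} N. Arrizabalaga, A. Mas, T. Sanz-Perela, and L. Vega, \emph{Eigenvalue curves for generalized MIT bag models}, Comm. Math. Phys. 397 (2023), 337--392.

\bibitem{Atkinson} F. V. Atkinson, \emph{Discrete and Continuous Boundary Problems}, Academic Press, 1964.

\bibitem{Baur} M. Baur, \emph{Exact Weyl formula for rectifiable Jordan domains}, arXiv:2612.01944.

\bibitem{Berezin} F. A. Berezin, \emph{Covariant and contravariant symbols of operators}, Math. USSR Izv. 6 (1972), 1117--1151.

\bibitem{ELV} L. Erd\H{o}s, M. Loss, and V. Vougalter, \emph{Diamagnetic behavior of sums of Dirichlet eigenvalues}, Ann. Inst. Fourier 50 (2000), 891--907.

\bibitem{Filonov} N. Filonov, \emph{On the P\'olya conjecture for the Neumann problem in planar convex domains}, Comm. Pure Appl. Math. 78 (2025).

\bibitem{FLPS} N. Filonov, M. Levitin, I. Polterovich, and D. A. Sher, \emph{P\'olya's conjecture for Euclidean balls}, Invent. Math. 234 (2023), 129--169.

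\bibitem{FrankLarson} R. L. Frank and S. Larson, \emph{Semiclassical inequalities for Dirichlet and Neumann Laplacians on convex domains}, preprint, 2024.

\bibitem{FLP} R. L. Frank, S. Larson, and P. Pfeiffer, \emph{Improved semiclassical eigenvalue estimates for the Laplacian and the Landau Hamiltonian}, preprint, 2025.

\bibitem{FLW} R. L. Frank, M. Loss, and T. Weidl, \emph{P\'olya's conjecture in the presence of a constant magnetic field}, J. Eur. Math. Soc. 11 (2009), 1365--1383.

\bibitem{GohbergKrein} I. C. Gohberg and M. G. Krein, \emph{Theory and Applications of Volterra Operators in Hilbert Space}, American Mathematical Society, 1970.

\bibitem{HJLW} X. He, R. Jiang, F. Lin, and Z. Wang, \emph{New qualitative and quantitative estimates for Neumann eigenvalues toward P\'olya's conjecture}, arXiv:2610.19455.

\bibitem{JiangLin} R. Jiang and F. Lin, \emph{P\'olya's conjecture up to $\epsilon$-loss and quantitative estimates for the remainder of Weyl's law}, Comm. Pure Appl. Math. (2026), e70058.

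\bibitem{Kato} T. Kato, \emph{Perturbation Theory for Linear Operators}, Springer, 1995.

\bibitem{Kellner} R. Kellner, \emph{On a theorem of P\'olya}, Amer. Math. Monthly 73 (1966), 856--858.

\bibitem{Kroger} P. Kr\"oger, \emph{Upper bounds for the Neumann eigenvalues on a bounded domain in Euclidean space}, J. Funct. Anal. 106 (1992), 353--357.

\bibitem{Laptev} A. Laptev, \emph{Dirichlet and Neumann eigenvalue problems on domains in Euclidean spaces}, J. Funct. Anal. 151 (1997), 531--545.

\bibitem{LaptevWeidl} A. Laptev and T. Weidl, \emph{Sharp Lieb--Thirring inequalities in high dimensions}, Acta Math. 184 (2000), 87--111.

\bibitem{LiYau} P. Li and S.-T. Yau, \emph{On the Schr\"odinger equation and the eigenvalue problem}, Comm. Math. Phys. 88 (1983), 309--318.

\bibitem{Melas} A. D. Melas, \emph{A lower bound for sums of eigenvalues of the Laplacian}, Proc. Amer. Math. Soc. 131 (2003), 631--636.

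\bibitem{Polya54} G. P\'olya, \emph{Mathematics and Plausible Reasoning, Vol. II}, Princeton University Press, 1954.

\bibitem{Polya61} G. P\'olya, \emph{On the eigenvalues of vibrating membranes}, Proc. London Math. Soc. 11 (1961), 419--433.

\bibitem{TangWang} Tang and Wang, preprint on the strict Dirichlet P\'olya inequality for bounded simply connected planar domains, 2026; as cited in G. Dai and L. Zhao, arXiv:2611.13910.

\bibitem{NeumannPolya} \emph{Strict Neumann P\'olya inequality for simply connected planar Lipschitz domains}, arXiv:2612.14211.

\end{thebibliography}

\end{document}
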